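# Exponentially transferable pseudopotentials for the plane wave approximation of eigenvalue problems with Coulomb potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct norm-conserving pseudopotentials that depend only on the nuclear charge and on the plane wave cutoff $M$. The resulting eigenvalues converge to the all-electron ones at the rate $\exp(-cM^{1/3})$, uniformly with respect to the surrounding potential and to the number and positions of the nuclei. We prove that no pseudopotential achieves a better exponent. After a universal linear correction of the pair densities, the same rate holds for the Hartree–Fock energy, and for the Kohn–Sham LDA energy under a coercivity assumption. We also bound from below the errors caused by omitting this correction and by removing the core states.

**Keywords.** Pseudopotential, transferability, plane waves, exponential convergence, Schrödinger equation, Hartree–Fock, Kohn–Sham.

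## 1. Introduction

The eigenfunctions of electronic structure models have cusps at the nuclei, and these cusps limit the accuracy of standard discretizations. Maday and Marcati [MM19] showed that an $hp$ discontinuous Galerkin method, graded towards the singular points, converges like $\exp(-bN^{1/4})$ in three dimensions with $N$ unknowns. The discrete space must then be rebuilt whenever the nuclei move.

Most computations on solids use instead a fixed space, spanned by the plane waves of frequency at most $M$. The eigenvalue error is then of order $M^{-3}$ [Dup18], so each nucleus is replaced by a *pseudopotential*. This operator is generated once per element and reused in every molecule and crystal. Its ability to remain accurate under such reuse is called *transferability*.

In this paper we determine how transferable a pseudopotential can be. We construct operators $K_{Z,M}$, localized near a nucleus of charge $Z$ and independent of everything else, for which

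$$|\lambda_j-\lambda_{j,M}|\le C\exp(-cM^{1/3}) \tag{1}$$

in all environments at once. Here $\lambda_j$ is an all-electron eigenvalue and $\lambda_{j,M}$ is its plane wave approximation. We then show that the exponent $1/3$ is optimal.

Norm-conserving pseudopotentials go back to [HSC79], and their separable form to [KB82]. Further matching conditions that improve transferability were proposed in [SAMJ89, GM92, Tet93, Ham13], and smooth all-electron potentials in [Gyg23]. On the mathematical side, Cancès and Mourad [CM16] proved the existence of pseudopotentials that are optimal for a given criterion. The plane wave error for a fixed pseudopotential is analyzed in [CCM12]. We know of no earlier theorem giving exponential convergence of a pseudopotential method to the all-electron limit, or a lower bound valid for all pseudopotentials.

There are other ways to accelerate plane waves. Algebraic rates are known for the variational form of Blöchl's projector augmented-wave (PAW) method [Blö94, BCD17, Dup20] and for post-processing [LS26]. Superalgebraic rates are known when atom-centered functions are added to the basis [CS15, LC19]. In PAW and in the augmented bases, the matrix of the surrounding potential is no longer its plane wave matrix. With a pseudopotential it is, and this constraint is the source of the difficulty.

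Our construction starts from a radial function $f$ that vanishes near the nucleus, equals one away from it, and is such that $f^2-1$ has many vanishing moments. Multiplication by $f$ erases the cusp and commutes with every potential. On polynomials in $x$ and $|x|$ it is also an isometry, and there it coincides with a finite-rank reflection. This reflection is a transformation of PAW type; unitary PAW transformations were introduced in [IPB+24]. We apply it only to the kinetic and nuclear terms.

In Section 2 we introduce the spaces and the models. Section 3 contains the regularity estimates, which rest on the Kustaanheimo–Stiefel transform as used in [FHHS09a, FHHS09b]. For weighted analytic estimates under more general singularities, see [MM19, MM20].

In Section 4 we construct the pseudopotential, exclude spurious eigenvalues ("ghost states"), and prove (1) in Theorem 1. Theorem 2 treats the Hartree–Fock and Kohn–Sham models, for which we add a universal correction of the pair densities. In the Hartree–Fock case this amounts to a separable two-body term, similar in form to the core polarization potentials of [MFM84].

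Section 5 is devoted to lower bounds. Theorem 3 shows that (1) is sharp. Since $N\simeq M^3$, the best rate for a transferable pseudopotential is $\exp(-cN^{1/9})$, which is slower than the $hp$ rate. Propositions 1 and 2 explain why we correct the densities and why we keep all the electrons. The results are asymptotic, and we have not tried to optimize the constants.

## 2. Notation and statement of the problem

Let $\Gamma\subset\mathbb R^3$ be a lattice, $\Omega=\mathbb R^3/\Gamma$, and let $\mathcal R\subset\Omega$ be a finite set of nuclei. We assume that the nuclei and their periodic copies are at mutual distance at least $8$. This can be arranged by a dilation, which rescales the charges.

When working near a nucleus we place it at the origin, and write $r=|x|$ and $B_\rho=\{r<\rho\}$. We denote by $\Omega_\rho$ the complement of all the balls $B_\rho(R)$, $R\in\mathcal R$. The $L^2$ norm is $\|\cdot\|$, and $H[v]$ is the quadratic form of an operator $H$. The positive constants $C,c$ may change from line to line and never depend on $M$.

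### 2.1. Analytic spaces

The Kustaanheimo–Stiefel map $\kappa:\mathbb R^4\simeq\mathbb C^2\to\mathbb R^3$ is

$$\kappa(z_1,z_2)=(2\operatorname{Re}z_1\bar z_2,\ 2\operatorname{Im}z_1\bar z_2,\ |z_1|^2-|z_2|^2).$$

It satisfies $|\kappa(y)|=|y|^2$, and its fibres are the orbits of $y\mapsto e^{it}y$. The *lift* of $g$ is $\hat g=g\circ\kappa$. We have $\Delta\hat g=4|y|^2\widehat{\Delta g}$ and

$$\int_{|y|^2<\rho}|\hat g|^2=\frac\pi4\int_{B_\rho}\frac{|g|^2}{r},\qquad \int_{|y|^2<\rho}|\nabla\hat g|^2=\pi\int_{B_\rho}|\nabla g|^2. \tag{2}$$

Moreover, $\hat g$ is analytic near $0$ if and only if $g=a+rb$ with $a,b$ analytic near $0$ [FHHS09a, Section 3 and Proposition 4.1].

For $0<\delta<1$, let $\mathcal A_\delta$ be the space of functions $W$ on $\Omega$ such that

1. $W|_{\Omega_1}$ extends to a bounded holomorphic function on the complex $\delta$-neighborhood of $\Omega_1$;
2. at each nucleus, $\hat W$ extends to a bounded holomorphic function on the complex $\delta$-neighborhood of $\{|y|^2\le3\}$.

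The norm $\|W\|_\delta$ is the supremum of all these extensions. The terms $rb$ must be allowed because they occur in self-consistent potentials.

We denote by $X_n$ the space of polynomials of degree at most $n$ in $(x,|x|)$, restricted to $B_2$. It is spanned by the functions $r^jY_{\ell m}$ with $\ell\le j\le n$, and $X_nX_{n'}\subset X_{n+n'}$.

### 2.2. Statement of the problem

Let $\mathcal V(\delta,A)$ be the class of real potentials $V$ with the following property. There are charges $|Z_R|\le A$ such that $V$ satisfies condition 1, and $V+Z_R/r$ satisfies condition 2 at $R$, both with bound $A$. A typical example is $V=-\sum_RZ_RG(\cdot-R)+W$, where $W\in\mathcal A_\delta$ and $G$ is the periodic Coulomb kernel of mean zero.

The operator $H=-\Delta+V$ has eigenvalues $\lambda_1\le\lambda_2\le\cdots$. By Hardy's inequality in the balls $B_1(R)$,

$$\tfrac12\|\nabla v\|^2-C\|v\|^2\le H[v]\le C\|v\|_{H^1}^2,\qquad C=C(A). \tag{3}$$

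Let $Y_M=\operatorname{span}\{e^{i\xi\cdot x}:\xi\in\Gamma^*,\ |\xi|\le M\}$, with orthogonal projection $P_M$. A *pseudopotential* is a Hermitian form $K_{Z,M}$ on $H^1(B_2)$ that depends only on $Z$ and $M$. It defines

$$H^{\rm ps}[\psi]=H[\psi]+\sum_{R\in\mathcal R}K_{Z_R,M}[\psi(R+\cdot)].$$

The discrete eigenpairs $(\lambda_{j,M},\psi_j)$ are those of $H^{\rm ps}$ on $Y_M$, with the usual $L^2$ scalar product.

We also consider closed-shell models with $n$ orthonormal orbitals $v=(v_1,\dots,v_n)$. Set $D(\sigma,\tau)=\iint G(x-y)\sigma(x)\overline{\tau(y)}$, and let

$$\mathcal E(v)=2\sum_iH[v_i]+\mathcal W\big((v_i\bar v_j)_{ij}\big),\qquad E=\inf\mathcal E .$$

The Hartree–Fock and Kohn–Sham interactions are

$$\mathcal W^{\rm HF}(\sigma)=\sum_{i,j}\big(2D(\sigma_{ii},\sigma_{jj})-D(\sigma_{ij},\sigma_{ij})\big),\qquad \mathcal W^{\rm KS}(\sigma)=\tfrac12D(\rho,\rho)+\int e_{\rm xc}(\rho),$$

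where $\rho=2\sum_i\sigma_{ii}$. The Hartree–Fock energy has a minimizer by compactness, and we assume nothing about it. In the Kohn–Sham case we make the following assumption, whose last part is a global form of the coercivity hypothesis of [CCM12].

**Assumption (KS).** The function $e_{\rm xc}\in C^1(\mathbb R)$ is analytic on $(0,\infty)$ and $|e'_{\rm xc}(t)|\le C(1+|t|^{1/3})$. There is a minimizer $u$ with strictly positive density $\rho_u$, and a constant $c_0>0$, such that for all orthonormal $v$

$$\mathcal E(v)-E\ge c_0\,\nu(v)^2,\qquad \nu(v)=\min_{O\ \rm unitary}\|v-uO\|_{H^1}.$$

## 3. Regularity of the solution

We call $u\in H^1(\Omega)$ *regular* if, for some $\delta'$ and $C$, the following holds. Its lift at each nucleus extends holomorphically to the $\delta'$-neighborhood of $\{|y|^2\le2\}$, with a bound $m_R$, and

$$\sum_Rm_R^2\le C\|u\|^2,\qquad \|\partial^\alpha u\|_{L^2(\Omega_2)}\le C\,\delta'^{-|\alpha|}\alpha!\,\|u\|\quad\text{for all }\alpha .$$

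Every element of $\mathcal A_\delta$ is regular. To obtain constants independent of the size of the system, we treat a whole spectral subspace at once.

**Lemma 1.** *Let $V\in\mathcal V(\delta,A)$. Every linear combination $u$ of eigenfunctions with eigenvalues at most $E_0$ is regular, with constants depending only on $\delta,A,E_0$. Moreover, $u\in\mathcal A_{\delta'}$ for some $\delta'>0$.*

*Proof.* By (3), $\|H^ju\|\le E_1^j\|u\|$ with $E_1=|E_0|+C$. The $\ell^2$-valued function $\mathbf w=((2E_1)^{-j}H^ju)_{j\ge0}$ therefore satisfies $\|\mathbf w\|_{H^1}\le C\|u\|$. It solves $-\Delta\mathbf w+V\mathbf w=2E_1S\mathbf w$, where $S$ is the left shift.

At a nucleus, put $W=V+Z/r$. Then

$$-\Delta\hat{\mathbf w}+4\big(|y|^2(\hat W-2E_1S)-Z\big)\hat{\mathbf w}=0 .$$

This holds across $y=0$, because $\hat{\mathbf w}\in H^1$ by (2) and a point has zero capacity in $\mathbb R^4$.

We now apply the interior analytic estimates [Hör63, Section 7.5]. Their proof uses only the $L^2$ estimate for $\Delta$ and the Leibniz rule, so it applies unchanged to Hilbert space valued functions. It gives $m_R\le C\|\mathbf w\|_{H^1(B_3(R))}$. For $x\in\Omega_2$, the same estimates for the unlifted equation give

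$$|\partial^\alpha u(x)|\le C\delta'^{-|\alpha|}\alpha!\,\|\mathbf w\|_{L^2(B_{1/2}(x))}.$$

We square these bounds, sum over $R$ and integrate over $x$. Finally, $u$ is analytic away from the nuclei and its lifts are analytic, so $u\in\mathcal A_{\delta'}$ by compactness. ∎

The next lemma is the periodic version of the result of [FHHS09b].

**Lemma 2.** *Let $u$ be a Hartree–Fock minimizer, or the minimizer in (KS). For some $\delta'>0$, the functions $u_i$ and $\phi_{ij}=G*(u_i\bar u_j)$ belong to $\mathcal A_{\delta'}$. In the second case, so does $e'_{\rm xc}(\rho_u)$.*

*Proof.* By the Euler–Lagrange equations and the Hardy and Sobolev inequalities, $u_i\in H^2(\Omega)$. Hence $u_i$ and $\phi_{ij}$ are continuous. Add the equations $-\Delta\phi_{ij}=4\pi(u_i\bar u_j-\delta_{ij}/|\Omega|)$ and take real and imaginary parts.

Away from the nuclei, and near them after lifting, we obtain a system $\Delta\mathbf w=\mathcal N(y,\mathbf w)$ with $\mathcal N$ analytic. In the Kohn–Sham case this uses $\rho_u>0$. Continuous weak solutions of such a system are smooth, and therefore analytic [Mor58]. ∎

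**Lemma 3.** *Suppose that $\hat g$ is holomorphic and bounded by $m$ in the $\delta'$-neighborhood of $\{|y|^2\le2\}$. With constants depending only on $\delta'$:*

(a) *for every $n$ there is $p\in X_n$ such that $\|g-p\|_{L^\infty(B_2)}+\|g-p\|_{H^1(B_2)}\le Cme^{-cn}$;*

(b) *for $0<|x_0|\le2$, the function $g$ extends holomorphically to $\{x\in\mathbb C^3:|x-x_0|<c|x_0|\}$, with bound $m$.*

*Proof.* By the Bernstein–Walsh theorem [Sic62] and Markov's inequality, a polynomial of degree $2n$ approximates $\hat g$ in $C^1$ on the real ball, with error $Cme^{-cn}$. Averaging over $y\mapsto e^{it}y$ does not increase the error. It produces a polynomial of degree $n$ in the products $z_i\bar z_j$, which are linear in $(x,|x|)$. Together with (2), this gives (a).

The map $\kappa$ has analytic local sections near the unit sphere. By homogeneity, a section near $x_0$ sends the complex ball in (b) within distance $Cc\sqrt{|x_0|}$ of a real point of $\{|y|^2\le2\}$. This gives (b) for small $c$. ∎

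## 4. Numerical approximation

Throughout this section $M$ is large and

$$L=\lfloor(M/C_*)^{1/3}\rfloor,\qquad d=8L+3,\qquad h=\frac1{12d^2},\qquad \Lambda=L^\beta .$$

The absolute constants $C_*$ and $\beta\ge1$ are fixed in Lemma 7 and Theorem 2, respectively. We write $L^{O(1)}$ for a power of $L$ whose exponent is absolute and independent of $\beta$.

### 4.1. The pseudopotential

**Lemma 4.** *There is a real function $f\in C^L([0,\infty))$ with $|f|\le2$, $f=0$ on $[0,h]$ and $f=1$ on $[1-h,\infty)$, such that*

$$\int_{B_1}(f(r)^2-1)\,p(x)\,dx=0\qquad\text{for all }p\in X_{8L}. \tag{4}$$

*Between the breakpoints $h,2h,1-2h,1-h$ it is a polynomial of degree at most $13L$. For $0<\tau\le1$, each polynomial piece is bounded by $CLe^{4\tau L}$ at complex points within distance $\tau h$ of its interval.*

*Proof.* Let $\vartheta(s)=c_L\int_0^s(4t(1-t))^Ldt$ on $[0,1]$, where $c_L\le2L+1$ is chosen so that $\vartheta(1)=1$. Extend $\vartheta$ by $0$ to the left and by $1$ to the right. Put $\theta(r)=\vartheta(r/h-1)$ and $\eta(r)=\theta(r)\theta(1-r)$.

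We seek $f=\theta+\eta q$, with $q$ a real polynomial of degree less than $d$. Let $\Pi$ be the $L^2(0,1)$ projection onto such polynomials. The spherical mean of $r^2p$ is one of them, so (4) follows from $\Pi(f^2-1)=0$. This equation reads

$$q=\tfrac12\Pi(1-\theta^2)+\Pi\big((1-\theta\eta)q\big)-\tfrac12\Pi(\eta^2q^2).$$

Expanding in Legendre polynomials gives $\|q\|_\infty\le d\|q\|_2$, and by duality $\|\Pi g\|_2\le d\|g\|_1$. Consider the ball $\|q\|_2\le1/(6d)$, on which $\|q\|_\infty\le1/6$. The three terms on the right behave as follows.

- The first has norm at most $dh=1/(12d)$.
- The second has Lipschitz constant at most $4hd^2=1/3$, since $1-\theta\eta$ is supported in a set of measure $4h$.
- The third has Lipschitz constant at most $1/6$.

The right side is thus a contraction of the ball, and $q$ exists.

Within distance $\tau$ of $[0,1]$ we have $|4t(1-t)|\le(1+2\tau)^2\le e^{4\tau}$. Within distance $h$ of $[0,1]$, Bernstein's inequality gives $|q|\le(1+C\sqrt h)^d\le C$. These two bounds prove the last assertion. ∎

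Suppose that $z\in H^1(B_2)$ coincides with an element of $X_{30L}$ on each of the five regions delimited by the breakpoints. Then

$$\|z\|_{L^\infty(B_2)}+\|z\|_{H^1(B_2)}\le CL^{O(1)}\|z\|. \tag{5}$$

To see this, expand $z$ in spherical harmonics and apply the Markov and Nikolskii inequalities on radial intervals, all of which have length at least $h$. Markov's inequality also gives $|f'|\le CL^{O(1)}$.

Let $\mathcal Z=(1-f)X_{4L}\subset H^1_0(B_1)$, and let $P_{\mathcal Z}$ be the $L^2$ projection onto it. We define the reflection

$$U=I-2P_{\mathcal Z}.$$

It is unitary and self-adjoint, and it does not change a function outside $B_1$. By (5), $U-I$ maps $L^2$ into $H^1\cap L^\infty$ with norm at most $CL^{O(1)}$. Its key property is

$$Uv=fv,\qquad U(fv)=v\qquad\text{whenever }v|_{B_1}\in X_{4L}|_{B_1}. \tag{6}$$

Indeed, $(1-f)v\in\mathcal Z$, while $(1+f)v\perp\mathcal Z$ by (4). Thus $U$ changes the sign of the first function and fixes the second.

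Let $Q$ be the orthogonal projection of $L^2(B_2)$ onto $X_L^\perp$, and put $a_Z[v]=\int_{B_2}(|\nabla v|^2-Z|v|^2/r)$. **The pseudopotential is**

$$K_{Z,M}[\psi]=a_Z[U\psi]-a_Z[\psi]+\Lambda\|QU\psi\|^2_{L^2(B_2)}. \tag{7}$$

By (6), $UQU$ is the identity minus the projection onto $fX_L$. Hence (7) has the usual structure of a local potential, here $\Lambda\mathbf 1_{B_2}$, plus a separable term. The latter has rank $O(L^3)=O(M)$.

On $\Omega$, we still write $U$ for the product of the reflections at all nuclei. We let $F$ be equal to $f(|x-R|)$ on each $B_2(R)$ and to $1$ elsewhere. We let $v^\perp$ be equal to $Qv$ on each $B_2(R)$ and to $0$ elsewhere.

### 4.2. Non pollution and completeness of the discrete spectrum

The surrounding potential is not conjugated by $U$ in (7). The next lemma shows that the resulting error is quadratic in $Qv$, up to a polynomial approximation error.

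**Lemma 5.** *For $\phi\in L^\infty(B_2)$, $w\in X_{3L}$ and $v,v'\in L^2(B_2)$,*

$$\Big|\int_{B_2}\phi\,\big(Uv\,\overline{Uv'}-v\bar v'\big)\Big|\le2\|w\|_{L^\infty(B_1)}\|Qv\|\|Qv'\|+2\|\phi-w\|_{L^\infty(B_1)}\|v\|\|v'\|.$$

*Proof.* The integrand vanishes outside $B_1$. Replacing $\phi$ by $w_1=\mathbf 1_{B_1}w$ therefore costs at most the second term.

Let $T=Uw_1U-w_1$. For $p\in X_L$, two applications of (6) give $Uw_1Up=U(fw_1p)=w_1p$. So $T$ vanishes on $X_L$, and for the same reason so does $T^*$. Hence $T=QTQ$, and $\|T\|\le2\|w_1\|_\infty$. ∎

**Lemma 6.** *Let $V\in\mathcal V(\delta,A)$, $\psi\in H^1(\Omega)$ and $v=U\psi$. With constants depending only on $\delta$ and $A$,*

$$\big|H^{\rm ps}[\psi]-H[v]-\Lambda\|v^\perp\|^2\big|\le C\|v^\perp\|^2+Ce^{-cL}\|v\|^2. \tag{8}$$

*Proof.* The expression between the bars equals

$$\sum_R\int_{B_2(R)}(V+Z_R/r)\,(|Uv|^2-|v|^2).$$

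Apply Lemma 5 in each ball, with the approximation of $V+Z_R/r$ given by Lemma 3(a). ∎

Since $\Lambda\to\infty$, the estimate (8) implies for large $M$ that

$$H^{\rm ps}[\psi]\ge H[U\psi]-Ce^{-cL}\|\psi\|^2\qquad\text{for all }\psi\in H^1(\Omega). \tag{9}$$

As $U$ is unitary, this excludes ghost states. For completeness of the spectrum we need good trial functions.

**Lemma 7.** *For a suitable absolute constant $C_*$, every regular $u$ satisfies, with $v=UP_MFu$,*

$$\|v-u\|_{H^1}+\|v^\perp\|\le Ce^{-cL}\|u\|.$$

*The constants depend only on the regularity constants of $u$.*

*Proof.* We first bound the Fourier tail of $Fu$. Fix a small $\tau>0$, depending on $\delta'$, and let $k=\lfloor\tau L\rfloor$. Since $F\in C^L$ vanishes near the nuclei, $Fu\in H^k(\Omega)$.

Let $x_0\in B_2(R)$ with $|x_0|>h$, away from the breakpoints. On the polydisc of radius $\tau h/6$ about $x_0$ we have $|\sqrt{x\cdot x}-|x_0||\le\tau h$. By Lemmas 3(b) and 4, the relevant piece of $Fu$ is holomorphic there and bounded by $CLe^{4\tau L}m_R$.

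For $|\alpha|=k$ we have $\alpha!\le(\tau L)^k$, so Cauchy's estimate gives

$$|\partial^\alpha(Fu)(x_0)|\le CL\,(6e^4L/h)^k\,m_R .$$

On $\Omega_2$ we have $F=1$ and use the definition of regularity. Altogether,

$$\|\partial^\alpha(Fu)\|\le CL(6e^4L/h)^k\|u\|.$$

Now $L/h\le1452L^3$. By Parseval's identity, if $C_*$ is a large enough absolute constant, then

$$\|(I-P_M)Fu\|_{H^1}\le CML\Big(\frac{6\sqrt3\,e^4L}{hM}\Big)^k\|u\|\le CMLe^{-k}\|u\|\le Ce^{-cL}\|u\|.$$

Applying $U$ costs only a factor $CL^{O(1)}$.

It remains to compare $U(Fu)$ with $u$. They agree on $\Omega_1$. On $B_2(R)$, choose $p\in X_L$ as in Lemma 3(a). By (6),

$$U(fu)-u=U\big(f(u-p)\big)-(u-p).$$

This has $H^1$ norm at most $CL^{O(1)}m_Re^{-cL}$. Also $\|Qu\|\le\|u-p\|\le Cm_Re^{-cL}$. Summing the squares over $R$ completes the proof. ∎

### 4.3. Convergence of the eigenfunctions and eigenvalues

**Theorem 1.** *Given $\delta,A,E_0$, there are $C,c,M_0>0$ such that the following holds for every lattice, every configuration of nuclei as in Section 2, every $V\in\mathcal V(\delta,A)$ and every $M\ge M_0$. Set $\varepsilon_M=C\exp(-cM^{1/3})$.*

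(i) *All discrete eigenvalues satisfy $\lambda_{j,M}\ge\lambda_j-\varepsilon_M$.*

(ii) *If $\lambda_j\le E_0$, then $|\lambda_{j,M}-\lambda_j|\le\varepsilon_M$.*

(iii) *Suppose that $\lambda_n\le E_0$ and $\gamma=\lambda_{n+1}-\lambda_n>0$. If $S_n$ is the span of the first $n$ exact eigenfunctions, then*

$$\sum_{j\le n}\operatorname{dist}_{H^1}(U\psi_j,S_n)^2\le n(1+\gamma^{-1})\,\varepsilon_M .$$

*Proof.* Part (i) follows from (9) and the min–max principle.

For (ii), let $u$ be a normalized combination of the first $j$ eigenfunctions, and let $\psi=P_MFu$. Lemmas 1 and 7, together with (3) and (8), give

$$\|\psi\|=1+O(e^{-cL}),\qquad H^{\rm ps}[\psi]\le\lambda_j+Ce^{-cL}.$$

The map $u\mapsto\psi$ is linear and injective, so the min–max principle gives the upper bound.

For (iii), the functions $v_j=U\psi_j$ are orthonormal. By (9) and (ii),

$$\sum_{j\le n}H[v_j]\le\sum_{j\le n}\lambda_j+Cne^{-cL}.$$

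Split $v_j=v_j'+v_j''$ with $v'_j\in S_n$ and $v_j''\perp S_n$. Bessel's inequality gives $\sum_j(H-\lambda_n)[v_j']\ge\sum_j(\lambda_j-\lambda_n)$. Therefore $\sum_j(H-\lambda_n)[v''_j]\le Cne^{-cL}$. Finally, (3) gives $\|v_j''\|^2_{H^1}\le C(1+\gamma^{-1})(H-\lambda_n)[v_j'']$. ∎

**Remark 1.** The proof applies without change to Bloch boundary conditions, uniformly in the quasi-momentum. If $Z>0$, one may also add to (7) any potential between $0$ and $Z/r$ supported in $B_h$. This preserves (9). By Hardy's inequality it costs at most $C\|(I-P_M)Fu\|_{H^1}^2$ on the trial functions, since $F=0$ on $B_h$. In particular, the Coulomb singularity can be removed from the local part of $H^{\rm ps}$.

### 4.4. Self-consistent models

The density of a pseudo-orbital $fv$ differs from that of $v$ by $(f^2-1)|v|^2$. We remove this difference by a linear projection.

For $p\in X_{2L}$, let $\Phi_p=|x|^{-1}*((f^2-1)p)$. We claim that

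$$\Phi_p=0\ \text{ outside }B_1,\qquad \int\Phi_p\,p'=0\quad\text{for all }p'\in X_{2L}. \tag{10}$$

The multipole moments of $(f^2-1)p$ of order $\ell\le2L$ vanish by (4). Those of higher order vanish by orthogonality of the spherical harmonics. This proves the first assertion.

Next, for $\ell\le j$, the potential of $\mathbf 1_{B_2}r^jY_{\ell m}$ is a combination of $r^{j+2}Y_{\ell m}$ and $r^\ell Y_{\ell m}$ inside $B_2$. Hence

$$\big(|x|^{-1}*(\mathbf 1_{B_2}p')\big)\big|_{B_2}\in X_{2L+2}. \tag{11}$$

The second assertion in (10) now follows from Fubini's theorem and (4).

By (10), $\Phi_p$ is also the periodic potential $G*((f^2-1)p)$, whatever the lattice. Choose a real $D$-orthonormal basis $(y_k)$ of $(f^2-1)X_{2L}$, with potentials $\Phi_k$. We define

$$\mathcal C\sigma=\sigma-P\sigma,\qquad P\sigma=\sum_{R}\sum_ky_k(\cdot-R)\int\Phi_k(\cdot-R)\,\sigma .$$

The functions $y_k$ and $\Phi_k$ depend only on $M$. The operator $P$ is the $D$-orthogonal projection onto the sum $\mathcal Y$ of the spaces $(f^2-1)X_{2L}$ at all nuclei.

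If $\sigma$ coincides with an element of $X_{2L}$ near each nucleus, on the whole ball $B_1(R)$, then $(F^2-1)\sigma\in\mathcal Y$. By (10), $\sigma$ is also $D$-orthogonal to $\mathcal Y$. Therefore

$$\mathcal C(F^2\sigma)=\sigma. \tag{12}$$

For $y\in\mathcal Y$, integration by parts gives $\|y\|^2\le C\|\nabla y\|D(y,y)^{1/2}$. With (5), it follows that $\|P\sigma\|\le CL^{O(1)}\|\sigma\|$.

The discrete energy is

$$\mathcal E_M(\psi)=2\sum_iH^{\rm ps}[\psi_i]+\mathcal W\big((\mathcal C(\psi_i\bar\psi_j))_{ij}\big).$$

We let $E_M$ be its minimum over orthonormal families in $Y_M$. For Hartree–Fock, inserting $\mathcal C$ is the same as replacing the Coulomb kernel by

$$G(x-y)-\sum_{R,k}\Phi_k(x-R)\Phi_k(y-R).$$

In the rest of this subsection, $C$ and $c$ may depend on the system. Given an orthonormal family $\psi$ in $Y_M$, we write

$$v_i=U\psi_i,\qquad v_i^0=v_i-v_i^\perp,\qquad \mu^2=\sum_i\|v_i^\perp\|^2.$$

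**Lemma 8.** *Let $\sigma=v_i\bar v_j$, $\sigma^0=v_i^0\overline{v_j^0}$ and $\sigma^1=\mathcal C(\psi_i\bar\psi_j)-\sigma$. Then*

$$\|\sigma-\sigma^0\|+\|\sigma^1\|\le CL^{O(1)}\mu. \tag{13}$$

*Moreover, for $\phi\in L^\infty(\Omega)$ and any choice of $w_R\in X_{3L}$,*

$$\Big|\int\phi\,\sigma^1\Big|\le CL^{O(1)}\max_R\big(\|w_R\|_{L^\infty(B_1(R))}\,\mu^2+\|\phi-w_R\|_{L^\infty(B_1(R))}\big). \tag{14}$$

*Proof.* We have $\|\psi_i\|_\infty\le CM^{3/2}$. By (5), the functions $\psi_i$, $v_i$ and $v_i^0$ are therefore all bounded by $CL^{O(1)}$.

By (6), $\psi_i=Fv_i^0+Uv_i^\perp$. So both $\sigma-\sigma^0$ and $\psi_i\bar\psi_j-F^2\sigma^0$ have norm at most $CL^{O(1)}\mu$. By (12),

$$\sigma^1=\mathcal C(\psi_i\bar\psi_j-F^2\sigma^0)-(\sigma-\sigma^0),$$

and (13) follows.

For (14), write $\sigma^1=(\psi_i\bar\psi_j-\sigma)-P(\psi_i\bar\psi_j)$. Lemma 5 controls the first term. The second is supported in the balls $B_1(R)$, has norm at most $CL^{O(1)}$, and integrates to zero against each $w_R$ by (4). ∎

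**Theorem 2.** *Let $V\in\mathcal V(\delta,A)$ and $n\ge1$. For the Hartree–Fock model, and for the Kohn–Sham model under (KS), there are $C,c>0$ such that for all large $M$*

$$|E_M-E|\le C\exp(-cM^{1/3}).$$

*In the Kohn–Sham case, every discrete minimizer also satisfies $\nu(U\psi)\le C\exp(-cM^{1/3})$.*

*Proof.* We compare $\mathcal E_M(\psi)$ with $\mathcal E(v)$ for an arbitrary orthonormal family $\psi$ in $Y_M$.

For two pair densities $\sigma$ and $\tau$, (13) gives

$$D(\sigma+\sigma^1,\tau+\tau^1)-D(\sigma,\tau)=D(\sigma^1,\tau^0)+D(\sigma^0,\tau^1)+O(L^{O(1)}\mu^2).$$

The potential $\phi=G*\tau^0$ is bounded by $CL^{O(1)}$. On $B_2(R)$ it is the sum of three terms: a polynomial as in (11), a multiple of $r^2$ due to the uniform background, and a harmonic function. Each is bounded by $CL^{O(1)}$.

We truncate the Taylor series of the harmonic part at degree $3L$. This yields $w_R\in X_{3L}$ with $\|\phi-w_R\|_{L^\infty(B_1)}\le CL^{O(1)}2^{-3L}$. By (14),

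$$|D(\sigma^1,\tau^0)|\le CL^{O(1)}\mu^2+Ce^{-cL},$$

and the same bound holds for $D(\sigma^0,\tau^1)$. This accounts for all the Hartree and exchange terms.

For the exchange-correlation term, write the corrected density as $\rho_v+\rho^1$. Since $\rho_u$ is continuous and positive, (KS) implies

$$|e_{\rm xc}'(t)-e_{\rm xc}'(\rho_u(x))|\le C|t-\rho_u(x)|\qquad\text{for all }t\in\mathbb R.$$

Consequently,

$$\Big|\int\big(e_{\rm xc}(\rho_v+\rho^1)-e_{\rm xc}(\rho_v)-e'_{\rm xc}(\rho_u)\rho^1\big)\Big|\le C\big(\|\rho_v-\rho_u\|+\|\rho^1\|\big)\|\rho^1\|.$$

The right side is at most $CL^{O(1)}(\nu(v)+\mu)\mu$. The linear term $\int e'_{\rm xc}(\rho_u)\rho^1$ is controlled by (14) and Lemmas 2 and 3(a).

Adding (8), we find an absolute constant $\beta_0\ge0$ such that

$$\big|\mathcal E_M(\psi)-\mathcal E(v)-2\Lambda\mu^2\big|\le CL^{\beta_0}\big(\mu^2+\nu(v)\mu\big)+Ce^{-cL}. \tag{15}$$

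The term $\nu(v)\mu$ is absent for Hartree–Fock. We now fix $\beta=2\beta_0+1$.

For Hartree–Fock, (15) gives $\mathcal E_M(\psi)\ge E-Ce^{-cL}$ for large $M$. For Kohn–Sham, (15), (KS) and Young's inequality give

$$\mathcal E_M(\psi)\ge E+\tfrac{c_0}2\nu(v)^2-Ce^{-cL}.$$

For the upper bound, let $u$ be an exact minimizer. By Lemmas 2 and 7, the Gram matrix of $(P_MFu_i)_i$ is $I+O(e^{-cL})$. Multiplying by its inverse square root gives an orthonormal family $\psi$ with $\|v-u\|_{H^1}+\mu\le Ce^{-cL}$. Since $\mathcal E$ is locally Lipschitz on $H^1$, (15) gives $E_M\le E+Ce^{-cL}$. The bound on $\nu$ follows by combining this with the preceding lower bound. ∎

## 5. Optimality results

In this section $\mathsf T$ is an *arbitrary* Hermitian operator on $Y_M$, which stands for the pseudo-Hamiltonian of a reference system. It may be nonlocal, of any norm, and tuned to that system. We require only that an additional potential $W$ enter through its plane wave matrix, and we write $\mathsf T+W$ for $\mathsf T+P_MW|_{Y_M}$. Constants may depend on $V$, but not on $\mathsf T$ or $M$.

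### 5.1. The exponent

**Theorem 3.** *Let $V\in\mathcal V(\delta,A)$. Suppose that $\lambda_j=\lambda_{j+1}$ has multiplicity exactly two, and that one of its eigenfunctions is nonzero at a nucleus of charge $Z\ne0$. Then there are $\delta_0,C>0$ such that, for all large $M$ and all $\mathsf T$,*

$$\sup_{W\ {\rm real},\ \|W\|_{\delta_0}\le1}\ \max_{k\le j+2}\ |\lambda_k(\mathsf T+W)-\lambda_k(H+W)|\ \ge\ \exp(-CM^{1/3}).$$

Theorem 1 bounds the same quantity by $C\exp(-cM^{1/3})$ when $\mathsf T$ is the matrix of $H^{\rm ps}$.

**Remark 2.** Every crystal with a nonzero nuclear charge satisfies the hypothesis on a suitable supercell. Indeed, the lowest Bloch band is even, and it is simple and analytic near $k=0$. It exceeds its minimum by at least $c\operatorname{dist}(k,\Gamma^*)^2$, by the ground state transformation [KS87]. On the supercell formed by $m$ cells in a row, with $m$ large, we therefore have $\lambda_1<\lambda_2=\lambda_3<\lambda_4$. The corresponding Bloch functions are uniformly close to the positive ground state, so they do not vanish at the nuclei.

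*Proof of Theorem 3.* Place the nucleus at $0$. Let $u_1,u_2$ be a real orthonormal basis of the eigenspace, with $u_1(0)\ne0$.

Let $s$ be a multiple of the reciprocal of $\sum_{\gamma\in\Gamma}e^{-|x-\gamma|}/|x-\gamma|$, normalized so that $0\le s\le1$. It is comparable to the distance from $0$, it is analytic elsewhere, and its lift is analytic. Using Lemma 1, choose $\delta_0$ such that $u_1,u_2,s\in\mathcal A_{\delta_0}$.

Let $\zeta^2>0$ be an upper bound for the supremum in the statement. We may assume that $\zeta$ is smaller than a constant depending on $V$. Put $n=\lceil M^{1/3}\rceil$. We shall prove that $\zeta\ge e^{-Cn}$.

*Step 1: the eigenvalues determine the pair densities.* Taking $W=0$ shows that $\mathsf T$ has two eigenvalues within $\zeta^2$ of $\lambda_j$, separated from the others by a fixed gap. Let $\mathsf m(W)$ and $\tilde{\mathsf m}(W)$ be the $2\times2$ matrices of $W$ on the exact eigenspace and on this spectral subspace of $\mathsf T$.

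Apply first-order perturbation theory to $\zeta W$, with $\|W\|_{\delta_0}\le1$. The remainders are $O(\zeta^2)$, with a constant depending only on the gap. Dividing by $\zeta$ and using homogeneity, we find that the eigenvalues of $\mathsf m(W)$ and $\tilde{\mathsf m}(W)$ differ by at most $C\zeta\|W\|_{\delta_0}$, for every real $W\in\mathcal A_{\delta_0}$.

Write $\mathsf m=m_0I+\vec m\cdot\vec\sigma$ in terms of the Pauli matrices, and similarly $\tilde{\mathsf m}=\tilde m_0I+\vec p\cdot\vec\sigma$. Then

$$|m_0-\tilde m_0|+\big||\vec m|-|\vec p|\big|\le C\zeta\|W\|_{\delta_0}.$$

Since $\mathsf m$ is real, $\vec m(W)$ lies in a fixed plane. It fills that plane, because $u_1^2-u_2^2$ and $u_1u_2$ are linearly independent. Choose $W_1,W_2$ such that $\vec m(W_1),\vec m(W_2)$ are orthonormal.

Testing with $W_1$, $W_2$ and $W_1+W_2$ shows that $\vec p(W_1),\vec p(W_2)$ are orthonormal up to $O(\zeta)$. A unitary change of basis rotates them onto $\vec m(W_1),\vec m(W_2)$, up to $O(\zeta)$. A general $W$ is a combination of $W_1$, $W_2$ and a function with $\vec m=0$. We thus obtain orthonormal $\psi_1,\psi_2\in Y_M$ such that

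$$\Big|\int W(\psi_a\bar\psi_b-u_au_b)\Big|\le C\zeta\|W\|_{\delta_0},\qquad a,b\in\{1,2\}. \tag{16}$$

Taking $W=u_2^2$, $u_1^2$ and $u_1u_2$ in (16), and expanding the square, we get

$$\|u_1\psi_2-u_2\psi_1\|^2\le C\zeta. \tag{17}$$

*Step 2: the ratio $g=u_2/u_1$ is not analytic at the nucleus.* Near $0$ we have $g=a+rb$, with $a,b$ analytic. We claim that $b\not\equiv0$.

The ratio is nonconstant by analytic continuation, and it solves $\Delta g+2\nabla\log u_1\cdot\nabla g=0$. The cusp condition gives

$$\nabla\log u_1=\mathbf v-\frac{Zx}{2r}+O(r)$$

for a constant vector $\mathbf v$. Suppose that $g=g(0)+g_k+g_{k+1}+\cdots$ were analytic, with homogeneous polynomials $g_l$ and $g_k\neq0$, $k\ge1$. The terms of degree $k-1$ in the equation would give

$$Zk\,g_k/r=\Delta g_{k+1}+2\mathbf v\cdot\nabla g_k.$$

The two sides have opposite parities under $x\mapsto-x$. Hence $g_k=0$, a contradiction.

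*Step 3: $\psi_1$ nearly vanishes near the nucleus.* We have $|\psi_a(z)|\le CM^{3/2}e^{M|\operatorname{Im}z|}$ for $z\in\mathbb C^3$. On a fixed small ball, $\Theta=\psi_2-g\psi_1$ has Lipschitz constant at most $CM^{5/2}$. By (17), its $L^2$ norm there is at most $C\zeta^{1/2}$. Interpolating these bounds gives $|\Theta|\le CM^{3/2}\zeta^{1/5}$ on that ball.

Let $\rho=C_1n^{-2}$, with $C_1$ fixed in Step 4. Then $M\rho\le C_1n$. For a unit vector $\omega$, consider

$$\Theta_\pm(t)=\psi_2(t\omega)-\big(a(t\omega)\pm t\,b(t\omega)\big)\psi_1(t\omega).$$

These functions are holomorphic and bounded by $e^{Cn}$ in $|t|<2\rho$. They equal $\Theta(t\omega)$ for $\pm t\in[0,\rho]$. The two-constants theorem, which is invariant under scaling, gives $|\Theta_\pm(t)|\le e^{Cn}\zeta^c$ for $|t|\le\rho$. Subtracting one from the other, we obtain

$$r\,|b(x)|\,|\psi_1(x)|\le e^{Cn}\zeta^c\qquad\text{on }B_\rho .$$

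The function $r^2b^2$ is analytic and not identically zero. By the Weierstrass preparation theorem, the set $\{r|b|\le t\}$ has measure at most $Ct^{c'}$ in a fixed small ball. We take $t=\zeta^{c/2}$ and use $|\psi_1|\le CM^{3/2}$ on that set. With a new constant $c$, this gives

$$\int_{B_\rho}|\psi_1|^2\le e^{Cn}\zeta^c. \tag{18}$$

*Step 4: an admissible potential detects this.* Let $T_n$ be the Chebyshev polynomial, and put

$$k_n(s)=\frac{1-T_n(1-2s)}{2n^2s}.$$

This is a polynomial of degree $n-1$. On $[0,1]$ it satisfies $0\le k_n\le\min(1,(n^2s)^{-1})$, and $k_n\ge4/\pi^2$ for $s\le n^{-2}$. Since $u_1$ is bounded and $u_1(0)\neq0$,

$$\int k_n(s)^5u_1^2\ge cn^{-6},\qquad \int s\,k_n(s)^5u_1^2\le Cn^{-8}.$$

For a large fixed $C_2$, the potential $W=(C_2n^{-2}-s)\,k_n(s)^5$ therefore satisfies $\int Wu_1^2\ge n^{-8}$.

Choose $C_1$ so that $W\le0$ outside $B_\rho$. For large $n$ we have $|W|\le1$ on $\Omega$. As $W$ is a polynomial of degree at most $5n$ in $s$, bounded on $[0,1]$, we also have $\|W\|_{\delta_0}\le e^{Cn}$. By (16) and (18),

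$$n^{-8}\le\int Wu_1^2\le\int_{B_\rho}|\psi_1|^2+Ce^{Cn}\zeta\le e^{Cn}\zeta^c .$$

Hence $\zeta\ge e^{-Cn}$. ∎

**Remark 3.** The proof uses perturbations of the form $a+rb$ at the nucleus, as self-consistent potentials are. If only perturbations analytic at the nucleus are allowed, Theorem 1 still applies, but we do not know the optimal exponent. We also make no claim of optimality for Theorem 2, where $\mathcal C$ modifies the action of the self-consistent potential.

### 5.2. The correction of the densities

Consider the Hartree–Fock model with $n=1$ and one nucleus per cell, of charge $Z\ne0$. Let $u\ge0$ be a minimizer, $\rho=u^2$ and $\phi=G*\rho$. By Lemma 2, $\phi$ is an admissible perturbation. Without the correction $\mathcal C$, the discrete energy is

$$E(\mathsf T)=\min_{\psi\in Y_M,\ \|\psi\|=1}\big(2\mathsf T[\psi]+D(|\psi|^2,|\psi|^2)\big).$$

No choice of $\mathsf T$ makes this energy and the associated linear problem both exponentially accurate.

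**Proposition 1.** *For all large $M$ and all $\mathsf T$,*

$$|E(\mathsf T)-E|+2\,|\lambda_1(\mathsf T+\phi)-\lambda_1(H+\phi)|\ge cM^{-7}.$$

*Proof.* The function $u$ is the positive ground state of $H+\phi$, so $E=2\lambda_1(H+\phi)-D(\rho,\rho)$. Let $\tilde\rho$ be the density of a discrete minimizer. Completing the square gives

$$E(\mathsf T)\ge2\lambda_1(\mathsf T+\phi)-D(\rho,\rho)+D(\tilde\rho-\rho,\tilde\rho-\rho).$$

The density $\tilde\rho$ has no frequencies above $2M$. On the other hand, $\rho=a+rb$ near the nucleus, with $b(0)=-Zu(0)^2\ne0$. Thus

$$\int\rho\,e^{-i\xi\cdot x}=-8\pi b(0)|\xi|^{-4}+O(|\xi|^{-5}).$$

It follows that $D(\tilde\rho-\rho,\tilde\rho-\rho)\ge c\sum_{|\xi|>2M}|\xi|^{-10}\ge cM^{-7}$. ∎

### 5.3. The core states

Practical pseudopotentials often discard the first $k-1$ states, so that the lowest discrete eigenvalue represents $\lambda_k$. This leaves an error that does not tend to zero as the cutoff grows.

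**Proposition 2.** *Suppose that $k\ge2$ and that $\lambda_k$ is simple. There are a real trigonometric polynomial $W$ and a constant $c>0$ such that, for every $M$ and every $\mathsf T$,*

$$\max_{t\in\{-1,0,1\}}|\lambda_1(\mathsf T+tW)-\lambda_k(H+tW)|\ge c.$$

*Proof.* With real orthonormal eigenfunctions $u_l$,

$$\frac{d^2}{dt^2}\lambda_k(H+tW)\Big|_{t=0}=2\sum_{l\ne k}\frac{(Wu_k,u_l)^2}{\lambda_k-\lambda_l}.$$

The right side depends continuously on $Wu_k\in L^2$, and it is positive when $Wu_k$ is replaced by $u_1$. Since $u_k\neq0$ almost everywhere, the products $Wu_k$ are dense in real $L^2$. We can therefore choose $W$ so that the second derivative is positive. After scaling $W$,

$$\lambda_k(H+W)+\lambda_k(H-W)-2\lambda_k=4c>0.$$

The corresponding second difference of $t\mapsto\lambda_1(\mathsf T+tW)$ is nonpositive, because this function is concave. ∎
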